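\documentclass[a4paper,11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\lhd$}}{\end{proof}}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Iso}{Iso}

\title{Weisfeiler-Leman Decompositions and Isomorphism Testing\\ in Time Quasipolynomial in the Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Weisfeiler-Leman algorithm detects the decomposition of a graph into $3$-connected components. For planar graphs, these components become rigid once three suitable vertices are fixed. On other surfaces they keep further symmetries, which are the obstacle to fast isomorphism testing.

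We prove that the $1$-dimensional algorithm, combined with minimum cuts, decomposes every $3$-connected graph without a $K_{3,t}$ minor into parts whose color classes have size polynomial in $t$. The separators have size polynomial in $t$ as well. The decomposition is isomorphism-invariant once three vertices are fixed, and it can be computed in polynomial time.

The main step shows that a connected set of vertices whose color classes stay large under all individualizations of three terminals has only $O(t^3)$ suitably disjoint paths to the terminals. Its proof compares random walks that follow the color classes.

As an application, we decide isomorphism of $n$-vertex graphs of Euler genus $g$ in time $2^{(\log g)^{O(1)}} \cdot n^{O(1)}$. This improves both of the best known explicit bounds, $2^{O(g^4\log g)} \cdot n^{O(1)}$ and $n^{(\log g)^{O(1)}}$. The dependence on $g$ matches Babai's bound for general graphs and cannot be improved without improving that bound.
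\end{abstract}

\section{Introduction}

The Weisfeiler-Leman (WL) algorithm \cite{WeisfeilerL68} colors the vertex tuples of a graph by repeated local counting. It appears in most approaches to the graph isomorphism problem, either as a complete test for a restricted class or as a way to prepare the input for methods from group theory. The best-known example of the second use is Babai's test \cite{Babai16}, which runs in time $2^{(\log n)^{O(1)}}$ on all $n$-vertex graphs. The algorithm needs such help in general, since no fixed dimension of it decides isomorphism \cite{CaiFI92}.

Much of its strength on sparse graphs comes from its interplay with separators. Kiefer and Neuen \cite{KieferN22} showed that $2$-WL implicitly computes the decomposition into $3$-connected components, on which the classical isomorphism test for planar graphs \cite{HopcroftT72} rests. This reduces questions about a minor-closed class to its $3$-connected members. In the plane, those are well understood. If three vertices on a common face of a $3$-connected planar graph are individualized, then $1$-WL gives every vertex its own color \cite{KieferPS19}. Building on the reduction of Kiefer and Neuen, Garc\'ia et al.\ \cite{GarciaMRV26} recently proved that $2$-WL identifies every planar graph.

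On other surfaces, $3$-connected graphs can be far from rigid. The dimension of the WL algorithm needed for graphs of Euler genus $g$ grows linearly in $g$ \cite{CaiFI92,GroheK19}. So the algorithm alone only recovers the running time $n^{O(g)}$ known since 1980 \cite{FilottiM80,Miller80}. Kawarabayashi \cite{Kawarabayashi15} gave a test with running time $f(g)\cdot n$ for a function $f$ that is not made explicit. The best explicit bounds are due to Neuen, who combined the WL algorithm with group theory to obtain the running times
\[
 n^{(\log g)^{O(1)}} \ \text{\cite{Neuen22}} \qquad\text{and}\qquad 2^{O(g^4\log g)}\cdot n^{O(1)} \ \text{\cite{Neuen24}}.
\]
Both of his algorithms work for all graphs without a $K_{3,t}$ minor, with $t$ in place of $g$. The two bounds are incomparable. The first is quasipolynomial for every $g$, but its degree in $n$ is unbounded. The second has fixed degree in $n$, but it is superpolynomial already for $g = \log n$.

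\paragraph{Our Contribution}

We obtain both advantages at once. We show that isomorphism of $n$-vertex graphs of Euler genus $g$ can be decided in time
\[
 2^{(\log g)^{O(1)}}\cdot n^{O(1)},
\]
and that the same bound, with $t$ in place of $g$, holds for graphs without a $K_{3,t}$ minor (Theorem~\ref{thm:iso} and Corollary~\ref{cor:genus}). In particular, the problem is in polynomial time as long as $g \le 2^{(\log n)^{\varepsilon}}$, for some absolute constant $\varepsilon>0$. Every $n$-vertex graph has Euler genus less than $n^2$. Hence a substantially better dependence on $g$ would give a faster test for all graphs, and a polynomial dependence would put graph isomorphism into~$\mathsf{P}$.

The algorithm follows from a decomposition theorem that continues where the decomposition into $3$-connected components stops. Let $G$ be $3$-connected without a $K_{3,t}$ minor, and fix three vertices. We compute, in polynomial time, an isomorphism-invariant tree decomposition of $G$ with adhesion $t^{O(1)}$ in which every bag carries an invariant coloring with classes of size $t^{O(1)}$ (Theorem~\ref{thm:decomposition}). The bags may be large, but all group-theoretic work on them can be done on a few color classes at a time. Consequently, we only ever call Babai's algorithm on $t^{O(1)}$ points.

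Neuen \cite{Neuen22} proved that such a graph becomes discrete if one alternates $1$-WL with splitting classes of size less than $t$ into singletons. In that process, a class is small only relative to all the earlier splits, and there can be many rounds. We replace the long sequence of splits by a single individualization of three vertices, and we cut off whatever it fails to make small. The difficulty is to keep the resulting separators from growing. To this end, we show that a connected set whose classes stay large cannot be fully linked to more than $16t^3$ terminals (Theorem~\ref{thm:linkage}). We first prove that such a set lies behind a separator consisting of just two small color classes. So among any three terminals, two send their paths through the same small class. A counting argument for random walks then shows that this cannot happen for all triples.

\paragraph{Further Related Work}

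For graphs excluding an arbitrary minor $K_h$, a bounded dimension of the WL algorithm decides isomorphism \cite{Grohe17}. There is also a test running in time $n^{(\log h)^{O(1)}}$ \cite{GroheNW23} and a fixed-parameter algorithm without an explicit dependence on $h$ \cite{LokshtanovPPS22}. For treewidth $k$, the known bounds are $2^{k(\log k)^{O(1)}}\cdot n^{O(1)}$ \cite{GroheNSW20} and $n^{(\log k)^{O(1)}}$ \cite{Wiebking20}.

Several of our ingredients are taken from earlier work. Finding minors by contracting color classes, as in Lemma~\ref{lem:fan}, goes back to \cite{Neuen22,GroheNW23}. Enlarging small separators and cutting behind large ones is the scheme used for invariant tree decompositions in \cite{LokshtanovPPS17}. Averaging over color classes is the idea behind fractional isomorphisms \cite{Tinhofer86}. Processing small color classes pair by pair is the classical approach to graphs of bounded color class size \cite{Babai79,FurstHL80}, and passing cosets up a tree decomposition follows \cite{GroheNSW20,GroheNW23}.

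\section{Preliminaries}

Throughout the paper, $t \ge 3$ is an integer. The degrees of all polynomial running times are independent of $t$.

\subsection{Graphs}

Graphs are finite, undirected, and simple. For $A\subseteq V(G)$, let $N(A)$ be the set of vertices outside $A$ with a neighbor in $A$, and let $N[A]\coloneqq A\cup N(A)$. A vertex set is \emph{connected} if it induces a connected subgraph, and we identify connected components with their vertex sets. A graph is \emph{$3$-connected} if it has at least four vertices and stays connected when at most two vertices are deleted. A \emph{colored graph} has colors on its vertices and on its ordered pairs of adjacent vertices, and isomorphisms must preserve them. A construction is \emph{invariant} if every isomorphism between two inputs carries the first output to the second.

By Euler's formula, a bipartite graph with $m\ge 3$ vertices and Euler genus at most $g$ has at most $2m-4+2g$ edges. The graph $K_{3,2g+3}$ has one edge more. Thus, graphs of Euler genus at most $g$ have no $K_{3,2g+3}$ minor.

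A \emph{tree decomposition} $(T,\beta)$ of $G$ assigns a \emph{bag} $\beta(u)\subseteq V(G)$ to every node $u$ of a tree $T$. Every edge has to lie in a bag, and the nodes whose bags contain a given vertex have to form a non-empty subtree. The \emph{adhesion} is the largest size of the intersection of two adjacent bags.

For all $A,B\subseteq V(G)$, we have the standard inequalities
\begin{align}
 |N(A\cap B)|+|N(A\cup B)| &\le |N(A)|+|N(B)|, \label{eq:sub}\\
 |N(A\setminus N[B])|+|N(B\setminus N[A])| &\le |N(A)|+|N(B)|. \label{eq:posi}
\end{align}
The first holds because $|N[A]|$ is a submodular function of $A$. The second follows from the inclusion $N(A\setminus N[B])\subseteq (N(A)\setminus B)\cup(N(B)\cap A)$ and its symmetric version. All four neighborhoods on the left-hand sides are contained in $N(A)\cup N(B)$.

\subsection{The Weisfeiler-Leman Algorithm}

We only need the $1$-dimensional algorithm. Given a graph $H$ and a vertex coloring $\lambda$, it repeatedly recolors each vertex with the pair consisting of its color and the multiset of the colors of its neighbors. After each round, the colors are replaced by their ranks in sorted order. The algorithm stops when no class splits. The resulting coloring $\chi$ is invariant and computable in polynomial time.

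A partition $\rho$ of $V(H)$ is \emph{equitable} if, for all classes $A,B\in\rho$, all vertices in $A$ have the same number of neighbors in $B$. The classes of $\chi$ form the coarsest equitable partition that refines $\lambda$. We denote it by $\pi$. The \emph{quotient} $H/\rho$ is the graph on the classes of $\rho$ in which two distinct classes are adjacent if some edge of $H$ joins them. If $\rho$ is equitable and $A,B$ are adjacent, then every vertex of $A$ has a neighbor in $B$.

By a \emph{triple} we mean an ordered triple $\tau=(x,y,z)$ of distinct vertices. To \emph{individualize} $\tau$ is to give $x$, $y$, and $z$ three new colors. We write $\chi_\tau$ for the coloring that $1$-WL computes after $\tau$ has been individualized in $(H,\lambda)$, and $\pi_\tau$ for its partition. Then $\pi_\tau$ is equitable, refines $\pi$, and has the classes $\{x\},\{y\},\{z\}$.

\paragraph{Permutation Groups}

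A \emph{coset} of bijections $\Omega\to\Omega'$ is a set $\theta\Gamma=\{\theta\circ\gamma\mid\gamma\in\Gamma\}$, where $\theta$ is a bijection and $\Gamma\le\Sym(\Omega)$. It is represented by $\theta$ and generators of $\Gamma$. In polynomial time, one can compute orbits, reduce generating sets to polynomial size, and compute images and preimages of cosets under an action of $\Gamma$ (see \cite{Seress03}). We use the following result as a black box.

\begin{theorem}[Babai \cite{Babai16}]\label{thm:babai}
There is a constant $c\ge 1$ with the following property. Given $\Gamma\le\Sym(\Omega)$ and two maps $f,f'$ defined on $\Omega$, the set $\{\gamma\in\Gamma\mid f'\circ\gamma=f\}$, which is empty or a coset, can be computed in time $2^{O((\log|\Omega|)^c)}$ times a polynomial in the input length.
\end{theorem}

By Helfgott's analysis \cite{HelfgottBD17}, one may take $c=3$.

\section{Three Vertices}\label{sec:three}

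We begin with the effect of individualizing a single triple. The goal of this section is to show that every large class is cut off from the triple by at most two small classes.

Throughout the section, $H$ is a graph without a $K_{3,t}$ minor, and $\rho$ is an equitable partition of $V(H)$ with three distinct singleton classes $\{x\},\{y\},\{z\}$. We call these three classes the \emph{roots}. A class is \emph{small} if it has fewer than $t$ vertices and \emph{large} otherwise.

\begin{lemma}\label{lem:fan}
Let $M$ be a class that is not a root. Suppose $H/\rho$ contains three paths from $M$ to the three roots that pairwise share only $M$. Then $M$ is small.
\end{lemma}

\begin{proof}
Let $B_x$ be the union of the classes other than $M$ on the path to $\{x\}$. Every vertex of $B_x$ other than $x$ has a neighbor in the next class on this path, so it can reach $x$ inside $B_x$. Hence $B_x$ is connected. Define $B_y$ and $B_z$ in the same way. The three sets are disjoint, and every vertex of $M$ has a neighbor in each of them. Contracting them shows that $K_{3,|M|}$ is a minor of $H$.
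\end{proof}

A \emph{lobe} is a non-empty connected set of classes in $H/\rho$ that contains no root and has at most two neighbors in $H/\rho$. Maximality of lobes refers to inclusion.

\begin{lemma}\label{lem:lobes}
The following statements hold.
\begin{enumerate}
 \item Every large class belongs to a lobe.
 \item Distinct maximal lobes are disjoint.
 \item All neighbors of a maximal lobe are small classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be large. Then $M$ is not a root. By Lemma~\ref{lem:fan} and the fan version of Menger's theorem, there is a set of at most two classes other than $M$ that meets all paths from $M$ to the roots. After deleting this set from $H/\rho$, the component of $M$ is a lobe. This proves the first statement.

For the other two, we use the following observation. If each of two lobes $\mathcal D,\mathcal D'$ contains a neighbor of the other, then $\mathcal D\cup\mathcal D'$ is a lobe. Indeed, the union is connected, and each of the two lobes has at most one neighbor outside it. So this situation cannot occur for two distinct maximal lobes.

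Suppose two distinct maximal lobes $\mathcal D,\mathcal D'$ intersect. Then $\mathcal D'$ has a class inside $\mathcal D$ and a class outside $\mathcal D$. Being connected, it contains a neighbor of $\mathcal D$. By symmetry, $\mathcal D$ contains a neighbor of $\mathcal D'$, which contradicts the observation.

Finally, suppose a large class $M$ is a neighbor of a maximal lobe $\mathcal D$. By the first two statements, $M$ lies in a maximal lobe $\mathcal D'$ that is disjoint from $\mathcal D$. The two lobes are adjacent, so each contains a neighbor of the other. This is again a contradiction.
\end{proof}

\section{Many Terminals}\label{sec:many}

We now let the triple range over a set of terminals. In the decomposition, the terminals will be the vertices that a bag shares with its parent.

\begin{definition}
A \emph{piece} is a pair $(H,S)$ with $S\subseteq V(H)$ and $|S|\ge3$ such that $C\coloneqq V(H)\setminus S$ is non-empty and connected and $N(C)=S$. The vertices in $S$ are the \emph{terminals}.
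\end{definition}

Let $(H,S)$ be a piece. We consider vertex colorings $\lambda$ of $H$ in which $S$ is a union of color classes. A vertex is \emph{thin} with respect to $\lambda$ if its class in $\pi_\tau$ has fewer than $t$ vertices for at least one triple $\tau$ of terminals. Let $\Theta$ be the set of thin vertices. Note that $S\subseteq\Theta$.

Our plan is to keep thin vertices in the current bag and to cut off the others. We call the components of $H-\Theta$ the \emph{bulks}. An \emph{enclosure} of a bulk $Z$ is a set $A$ with
\[
 Z\subseteq A\subseteq C\qquad\text{and}\qquad N(A)\subseteq\Theta.
\]
Let $\kappa(Z)$ be the minimum of $|N(A)|$ over all enclosures $A$ of $Z$. Equivalently, $\kappa(Z)$ is the minimum size of a subset of $\Theta$ that meets all paths from $S$ to $Z$: the component of $Z$ after deleting such a subset is an enclosure. So $\kappa(Z)$ is the value of a maximum flow from $S$ to $Z$ in which thin vertices have capacity~$1$ and all other vertices have infinite capacity.

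Since $C$ is an enclosure, we have $\kappa(Z)\le|S|$. We call $Z$ \emph{full} if $\kappa(Z)=|S|$, and we let $Y$ be the union of all full bulks. The coloring $\lambda$ is \emph{settled} if both $\Theta$ and $Y$ are unions of classes of $\pi$.

\begin{lemma}\label{lem:settled}
For every piece, a settled coloring can be computed invariantly in polynomial time.
\end{lemma}

\begin{proof}
Start with the coloring that only distinguishes $S$ from $C$. Compute $\chi$, $\Theta$, and $Y$, using $1$-WL and maximum flows. If the coloring is not settled, recolor each vertex $v$ by $\chi(v)$ together with the information whether $v\in\Theta$ and whether $v\in Y$, and repeat. Every repetition strictly refines $\pi$, so there are at most $|V(H)|$ of them. All steps are invariant.
\end{proof}

The next theorem is our main technical result.

\begin{theorem}\label{thm:linkage}
Let $(H,S)$ be a piece with a settled coloring. Suppose $H$ has no $K_{3,t}$ minor and $|S|>16t^3$. Then no bulk is full.
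\end{theorem}

Let us first explain the idea. If there is a full bulk, then every terminal can send a random walk to $Y$ such that each thin vertex is used at most once in expectation. After a triple is individualized, the three walks have to cross a separator made of two small classes. By symmetry, they are spread evenly over each class. So two of the three walks pass through a common vertex, each with probability at least $1/(2t)$. On the other hand, a small separator lets only few walks through, and this will limit the number of terminals with which a given terminal can be paired in this way.

\begin{proof}
Suppose towards a contradiction that $Y\ne\emptyset$.

\begin{claim}\label{cl:separator}
For every triple $\tau$ of terminals, there is a set $D\supseteq Y$ that contains no vertex of $\tau$ such that $N(D)$ is the union of at most two classes of $\pi_\tau$, each of size less than $t$. In particular, $N(D)\subseteq\Theta$ and $|N(D)|<2t$.
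\end{claim}

\begin{claimproof}
We apply Lemma~\ref{lem:lobes} to $\pi_\tau$. Let $Z$ be a full bulk and $v\in Z$. As $v$ is not thin, its class is large and lies in a maximal lobe. Let $D$ be the union of the classes in this lobe. Then $D$ avoids $\tau$, and $N(D)$ is the union of at most two small classes. The set $Z$ is connected and contains no thin vertex, so $Z\subseteq D$.

The set $N(D)\cup(S\cap D)$ consists of thin vertices and meets all paths from $S$ to $Z$. Since $Z$ is full, we get
\[
 |S\cap D|\ \ge\ |S|-|N(D)|\ >\ |S|-2t\ >\ |S|/2.
\]
Distinct maximal lobes are disjoint, so only one of them can contain more than half of the terminals. Hence all full bulks lie in the same set $D$.
\end{claimproof}

Next, we define the random walks. Fix a full bulk $Z$. By the integral max-flow min-cut theorem, there are $|S|$ paths from $S$ to $Z$ such that every thin vertex lies on at most one of them. The terminals are thin, so exactly one of these paths starts in each $s\in S$. Call it $P_s$.

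For $x\in S$, the random walk $\omega_x$ is generated as follows. Choose $s$ uniformly from the class of $x$ in $\pi$, which is a subset of $S$. Let $A_0,\dots,A_\ell$ be the classes of $\pi$ that contain the successive vertices of $P_s$. The walk starts in $x\in A_0$, and in step $i\in\{1,\dots,\ell\}$ it moves to a uniformly random neighbor in $A_i$. This is possible because $\pi$ is equitable: every vertex of $A_{i-1}$ has the same number $d_i\ge1$ of neighbors in $A_i$. The coloring is settled, so $A_\ell\subseteq Y$. Thus $\omega_x$ always ends in $Y$.

\begin{claim}\label{cl:congestion}
For every $v\in\Theta$, we have $\sum_{x\in S}\Pr[\omega_x\text{ visits }v]\le1$.
\end{claim}

\begin{claimproof}
Fix $s$ and the corresponding classes $A_0,\dots,A_\ell$. If the walk along these classes starts in a uniformly random vertex of $A_0$, then its position after step $i$ is uniform on $A_i$. This follows by induction, since all vertices of $A_i$ have the same number of neighbors in $A_{i-1}$.

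Let $A$ be the class of $v$ in $\pi$. For each $x\in A_0$, the walk $\omega_x$ chooses $s$ with probability $1/|A_0|$. So the choice $s$ contributes exactly $|V(P_s)\cap A|/|A|$ to the total expected number of visits to $v$ by all walks. The coloring is settled, so $A\subseteq\Theta$, and every vertex of $A$ lies on at most one path $P_s$. Therefore these contributions sum to at most $1$.
\end{claimproof}

Two distinct terminals $x,y$ are \emph{partners} if there are a set $D\supseteq Y$ and a vertex $m\in N(D)$ such that
\begin{itemize}
 \item $x,y\notin D$, $N(D)\subseteq\Theta$, and $|N(D)|<2t$, and
 \item for each of $\omega_x$ and $\omega_y$, the probability that $m$ is the first vertex of $N(D)$ on the walk is at least $1/(2t)$.
\end{itemize}

\begin{claim}\label{cl:triple}
Among any three distinct terminals, two are partners.
\end{claim}

\begin{claimproof}
Let $\tau$ be a triple of terminals, let $D$ be given by Claim~\ref{cl:separator}, and put $R\coloneqq N(D)$. Let $x$ be a vertex of $\tau$. The walk $\omega_x$ starts outside $D$ and ends in $D$, so it visits $R$. We show that the distribution of the first vertex of $R$ on the walk is constant on the classes of $\pi_\tau$.

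Condition on the choice of $s$, and hence of $A_0,\dots,A_\ell$. Let $p_i(v)$ be the probability that the walk is in $v$ after step $i$ and has not been in $R$ at any earlier time. Then $p_0$ is the indicator function of $\{x\}$, which is a class of $\pi_\tau$. For $i\ge1$, the function $p_i$ vanishes outside $A_i$, and for $v\in A_i$ we have
\[
 p_i(v)=\frac1{d_i}\sum_{u\in N(\{v\})\setminus R}p_{i-1}(u).
\]
Both $A_i$ and $R$ are unions of classes of the equitable partition $\pi_\tau$. By induction, each $p_i$ is constant on these classes. A vertex $v\in R$ is the first vertex of $R$ on the walk with probability $\sum_i p_i(v)$. Averaging over $s$ gives the assertion.

Now $R$ consists of at most two classes, each of size less than $t$. So for one of these classes, each of its vertices is the first vertex of $R$ on $\omega_x$ with probability at least $1/(2t)$. Assign this class to $x$. Two of the three vertices of $\tau$ are assigned the same class. Any vertex $m$ of that class shows that they are partners.
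\end{claimproof}

\begin{claim}\label{cl:degree}
Every terminal has fewer than $8t^3$ partners.
\end{claim}

\begin{claimproof}
Let $y_1,\dots,y_r$ be the partners of $x$, with witnesses $(D_i,m_i)$, and put $R_i\coloneqq N(D_i)$. For $j\in\{1,\dots,r\}$, let
\[
 I_j\coloneqq\{i\mid m_i\notin D_j\}.
\]
Let $i\in I_j$. With probability at least $1/(2t)$, the walk $\omega_{y_i}$ visits $m_i$. It ends in $Y\subseteq D_j$, so in this event it also visits $R_j$. Applying Claim~\ref{cl:congestion} to the vertices of $R_j$, we obtain
\[
 \frac{|I_j|}{2t}\ \le\ \sum_{y\in S}\Pr[\omega_y\text{ visits }R_j]\ \le\ |R_j|\ <\ 2t.
\]
Hence $|I_j|<4t^2$.

For an outcome of $\omega_x$, let $J$ be the set of all $i$ for which $m_i$ is the first vertex of $R_i$ on the walk. If $J\neq\emptyset$, choose $j\in J$ such that the first visit to $R_j$ is as late as possible. The walk starts outside $D_j$, so it stays outside $D_j$ up to and including this visit. By that time, it has visited $m_i$ for every $i\in J$. Thus $J\subseteq I_j$. So $|J|<4t^2$ for every outcome. On the other hand, the expectation of $|J|$ is at least $r/(2t)$. It follows that $r<8t^3$.
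\end{claimproof}

By Claim~\ref{cl:degree}, any two terminals together with all of their partners make up at most $16t^3<|S|$ terminals. So we can greedily choose three terminals no two of which are partners. This contradicts Claim~\ref{cl:triple}.
\end{proof}

\section{Building the Decomposition}\label{sec:decomposition}

In this section, we turn Theorem~\ref{thm:linkage} into a tree decomposition. We first choose an enclosure for every bulk in such a way that the choices do not interfere. Here it is important that separators are only allowed to contain thin vertices, since this prevents the enclosure of one bulk from cutting through another bulk.

\begin{lemma}\label{lem:enclosures}
Let $(H,S)$ be a piece with a coloring as in Section~\ref{sec:many}. For every bulk $Z$, there is a unique inclusion-minimal enclosure $A(Z)$ among those with exactly $\kappa(Z)$ neighbors. It is connected and can be computed in polynomial time. For any two bulks $Z,Z'$, one of the sets $A(Z),A(Z')$ contains the other, or they are disjoint and not joined by an edge.
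\end{lemma}

\begin{proof}
The intersection and the union of two enclosures of $Z$ are enclosures of $Z$. By \eqref{eq:sub}, the enclosures with $\kappa(Z)$ neighbors are therefore closed under intersection, which gives $A(Z)$. It is the side of $Z$ in the minimum cut closest to $Z$, so it is found by a maximum flow computation. The component of $H[A(Z)]$ containing $Z$ is an enclosure whose neighborhood is contained in $N(A(Z))$. By minimality, $A(Z)$ is connected.

Let $A\coloneqq A(Z)$ and $B\coloneqq A(Z')$. All vertices of $N(A)$ are thin, while $Z'$ is connected and has no thin vertex. Hence either $Z'\subseteq A$ or $Z'\cap N[A]=\emptyset$. The same holds for $Z$ and $B$.

Suppose $Z'\subseteq A$. Then $A\cup B$ is an enclosure of $Z$, so $|N(A\cup B)|\ge|N(A)|$. By \eqref{eq:sub}, the enclosure $A\cap B$ of $Z'$ has at most $|N(B)|$ neighbors. The minimality of $B$ gives $B\subseteq A$. Symmetrically, $Z\subseteq B$ implies $A\subseteq B$.

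In the remaining case, $A\setminus N[B]$ is an enclosure of $Z$ and $B\setminus N[A]$ is an enclosure of $Z'$. They have at least $|N(A)|$ and $|N(B)|$ neighbors, respectively, and \eqref{eq:posi} forces equality in both cases. The minimality of $A$ now gives $A\cap N[B]=\emptyset$.
\end{proof}

From now on, we put
\[
 K\coloneqq 2^{12}t^{10}\qquad\text{and}\qquad q\coloneqq tK^3 .
\]
The next lemma constructs a single bag.

\begin{lemma}\label{lem:bag}
Let $(H,S)$ be a piece with $|S|\le K$ such that $H$ has no $K_{3,t}$ minor. One can compute, invariantly and in polynomial time, a set $X$ with $S\subsetneq X\subseteq V(H)$ and a coloring $\gamma$ of $X$ such that
\begin{enumerate}
 \item every component of $H-X$ has at most $K$ neighbors,
 \item every color class of $\gamma$ has at most $q$ vertices, and
 \item the color $\gamma(v)$ records whether $v\in S$.
\end{enumerate}
\end{lemma}

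\begin{proof}
Let $C\coloneqq V(H)\setminus S$. We distinguish two cases according to the number of terminals.

First suppose that $|S|\le16t^3$. We use the coloring that only distinguishes $S$ from $C$. Let $\tau$ be a triple of terminals. The classes of $\pi_\tau$ inside $C$ form a connected subgraph of $H/\pi_\tau$, and each of the three roots has a neighbor in it. Attach each root to this subgraph by one edge, and take a minimal subtree that contains the three roots. Its leaves are exactly the roots, so it has a vertex of degree $3$. By Lemma~\ref{lem:fan}, this vertex is a small class, and it lies in $C$.

Among the small classes of $\pi_\tau$ inside $C$, let $M_\tau$ be the one with the least color under $\chi_\tau$. Let $X$ be the union of $S$ and all sets $M_\tau$. Then $S\subsetneq X$ and
\[
 |X|\le 16t^3+(16t^3)^3(t-1)\le K.
\]
So all three conditions hold if we take the indicator function of $S$ as $\gamma$.

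Now suppose that $|S|>16t^3$. Compute a settled coloring by Lemma~\ref{lem:settled}, and define
\[
 X\coloneqq V(H)\setminus\bigcup_{Z\text{ bulk}}A(Z).
\]
Then $S\subseteq X\subseteq\Theta$. By Lemma~\ref{lem:enclosures}, the components of $H-X$ are the maximal sets among the $A(Z)$. By Theorem~\ref{thm:linkage}, each of them has fewer than $|S|\le K$ neighbors. In particular, none of them equals $C$. As $C$ is connected, it follows that $X\ne S$.

For $v\in X$, let $\gamma_0(v)$ be the least color $\chi_\tau(v)$ over those triples $\tau$ of terminals for which the class of $v$ in $\pi_\tau$ is small. There is such a triple because $v$ is thin. For a fixed color and a fixed triple $\tau$, fewer than $t$ vertices can receive this color through $\tau$. So the classes of $\gamma_0$ have at most $t|S|^3\le q$ vertices. Let $\gamma(v)$ consist of $\gamma_0(v)$ and the information whether $v\in S$.

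In both cases, all steps are invariant and take polynomial time.
\end{proof}

\begin{theorem}\label{thm:decomposition}
Let $G$ be a $3$-connected graph without a $K_{3,t}$ minor, and let $\tau_0$ be a triple of vertices. One can compute, invariantly for $(G,\tau_0)$ and in polynomial time, a rooted tree decomposition $(T,\beta)$ of $G$ and a coloring $\gamma_u$ of each bag $\beta(u)$ such that
\begin{enumerate}
 \item the root bag consists of the vertices of $\tau_0$,
 \item the adhesion is at most $K=2^{12}t^{10}$, and
 \item every color class of every $\gamma_u$ has at most $q=2^{36}t^{31}$ vertices.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S_0$ be the set of vertices of $\tau_0$. We take $S_0$ as the root bag and color its vertices by their positions in $\tau_0$.

Every non-empty connected set $C\subseteq V(G)\setminus S_0$ has at least three neighbors. Otherwise, some vertex of $S_0$ would lie outside $N[C]$, and $N(C)$ would separate it from $C$. So $(G[N[C]],N(C))$ is a piece.

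Each node other than the root is indexed by such a set $C$ with $|N(C)|\le K$. The children of the root are the components of $G-S_0$. The bag $X$ of the node $C$ and its coloring are obtained by applying Lemma~\ref{lem:bag} to $(G[N[C]],N(C))$. The children of $C$ are the components of $G[C\setminus X]$. They have at most $K$ neighbors, and they are proper subsets of $C$, so the recursion is well defined and terminates.

The bag of a node $C$ meets the bag of its parent exactly in $N(C)$, and the bags in the subtree of $C$ cover exactly $N[C]$. By induction from the leaves, we obtain a tree decomposition of adhesion at most $K$. Every bag contains a vertex that is not in the bag of its parent, so there are at most $|V(G)|$ nodes. Invariance and the running time follow from Lemma~\ref{lem:bag}.
\end{proof}

\section{New Bounds for Graphs of Genus $\boldsymbol{g}$}\label{sec:iso}

We now use the decomposition to test isomorphism. Below, $c$ is the constant from Theorem~\ref{thm:babai}.

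\begin{theorem}\label{thm:iso}
Isomorphism of $n$-vertex graphs without a $K_{3,t}$ minor can be decided in time $2^{O((\log t)^c)}\cdot n^{O(1)}$.
\end{theorem}

The proof is a dynamic program along the decomposition. We first show how to handle groups with small orbits. We then reduce the work at one bag to this case, and finally we assemble the algorithm.

\subsection{Small Orbits}

\begin{lemma}\label{lem:orbits}
Let $J,J'$ be colored graphs on $m$ vertices. Let $\theta\Gamma$ be a coset of bijections $V(J)\to V(J')$ such that all orbits of $\Gamma$ have size at most $d$, where $d\ge2$. Then the set of isomorphisms from $J$ to $J'$ in $\theta\Gamma$ can be computed in time $2^{O((\log d)^c)}\cdot m^{O(1)}$.
\end{lemma}

\begin{proof}
Regard $J$ and $J'$ as colorings of all ordered pairs of vertices, with an extra color for non-edges and with the vertex colors on the diagonal. We go through the at most $m^2$ ordered pairs $(O,O')$ of orbits of $\Gamma$. We maintain the set of those elements of $\theta\Gamma$ that preserve the colors on all sets $O\times O'$ treated so far. If this set becomes empty, we stop. Otherwise it is a coset $\theta_1\Gamma_1$ with $\Gamma_1\le\Gamma$.

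To treat the next pair, let $\Omega\coloneqq O\times O'$. The group $\Gamma_1$ acts on $\Omega$, and $|\Omega|\le d^2$. For $(u,v)\in\Omega$, let $f(u,v)$ be the color of $(u,v)$ in $J$, and let $f'(u,v)$ be the color of $(\theta_1(u),\theta_1(v))$ in $J'$. Apply Theorem~\ref{thm:babai} to $f$, $f'$, and the group induced by $\Gamma_1$ on $\Omega$. Take the preimage of the result in $\Gamma_1$, compose it with $\theta_1$, and reduce the generating set to polynomial size. This gives the next coset. After the last pair, exactly the isomorphisms remain.
\end{proof}

\subsection{A Single Bag}

Let $D$ and $D'$ be vertex sets in colored graphs $J$ and $J'$. We write $\Iso(D,D')$ for the set of bijections $N(D)\to N(D')$ that extend to an isomorphism from $J[N[D]]$ to $J'[N[D']]$. This set is empty or a coset.

\begin{lemma}\label{lem:glue}
Let $J,J'$ be colored graphs with at most $n$ vertices and without a $K_{3,t}$ minor. Let $X\subseteq V(J)$ and $X'\subseteq V(J')$ carry colorings $\gamma,\gamma'$ whose classes have size at most $q$. Suppose that every component of $J-X$ and of $J'-X'$ has at least $3$ and at most $K$ neighbors, and that $\Iso(D,D')$ is known for all pairs of these components, in the same graph or in different graphs. Then the set
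\[
 \Phi\coloneqq\{\varphi|_X\mid \varphi\colon J\cong J',\ \varphi(X)=X',\ \gamma'\circ\varphi|_X=\gamma\}
\]
can be computed in time $2^{O((\log t)^c)}\cdot n^{O(1)}$.
\end{lemma}

\begin{proof}
A bijection $\psi\colon X\to X'$ belongs to $\Phi$ if and only if both of the following hold.
\begin{enumerate}
 \item[(a)] It is an isomorphism from $J[X]$ to $J'[X']$ with $\gamma'\circ\psi=\gamma$.
 \item[(b)] There is a bijection $\sigma$ from the components of $J-X$ to those of $J'-X'$ such that $\psi|_{N(D)}\in\Iso(D,\sigma(D))$ for every component $D$.
\end{enumerate}
Indeed, the conditions are necessary. They are sufficient because there are no edges between distinct components, so the extensions of $\psi$ to the components combine to an isomorphism.

We encode (b) by extra vertices. For every component $D$ of $J-X$, take a new copy $\widehat N(D)$ of the set $N(D)$. Let $\widehat J$ be obtained from $J[X]$ by adding these copies and joining each new vertex to its original by an edge. The new vertices and edges get a new color. Define $\widehat J'$ in the same way.

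Call two components \emph{similar} if $\Iso(D,D')\ne\emptyset$ and their neighborhoods carry the same multiset of colors under $\gamma$ or $\gamma'$. This is an equivalence relation. Let $\Delta$ be the set of bijections $V(\widehat J)\to V(\widehat J')$ that
\begin{itemize}
 \item map $X$ to $X'$ and carry $\gamma$ to $\gamma'$, and
 \item map each set $\widehat N(D)$ onto a set $\widehat N(D')$, for a similar component $D'$, by the copy of a map in $\Iso(D,D')$.
\end{itemize}
An element of $\Delta$ preserves the new edges if and only if its map on each $\widehat N(D)$ is the copy of its map on $N(D)$. So, by (a) and (b), the set $\Phi$ consists of the restrictions to $X$ of those elements of $\Delta$ that are isomorphisms from $\widehat J$ to $\widehat J'$.

If some color or some similarity class occurs with different multiplicities on the two sides, then $\Delta$ and $\Phi$ are empty. Otherwise $\Delta=\theta\Gamma$, where $\Gamma$ is a direct product. It has one symmetric group for each color class of $\gamma$. For each similarity class with $r$ components in $J$, it has one wreath product of the group $\Iso(D,D)$ with the symmetric group of degree $r$, where $D$ is a member of the class. We can write down $\theta$ and generators of $\Gamma$ in polynomial time.

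It remains to bound the orbits of $\Gamma$. Those inside $X$ have size at most $q$. Consider a similarity class of components of $J-X$, and fix the colors of three distinct neighbors of one member. Then every member has three distinct neighbors with these colors, and there are at most $q^3$ such triples in $X$. Fewer than $t$ components are adjacent to all three vertices of a given triple, since otherwise $J$ would have a $K_{3,t}$ minor. So the class has fewer than $tq^3$ members, and the corresponding orbits have size less than $Ktq^3$.

Thus all orbits have size $t^{O(1)}$. Since $\widehat J$ has $O(n^2)$ vertices, Lemma~\ref{lem:orbits} completes the proof.
\end{proof}

\subsection{The Algorithm}

The last ingredient is the classical reduction to $3$-connected graphs.

\begin{lemma}[Hopcroft and Tarjan \cite{HopcroftT72,HopcroftT73}; see also \cite{KieferN22,Neuen22}]\label{lem:3connected}
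Isomorphism of two graphs can be decided in polynomial time with an oracle for isomorphism of colored $3$-connected graphs, where every graph given to the oracle is, apart from its colors, a minor of one of the two input graphs.
\end{lemma}

We recall the argument. The decompositions into blocks and into triconnected components are unique and computable in polynomial time. Each triconnected component is a bond, a cycle, or a $3$-connected minor of the input. One roots the decomposition trees at their centers and numbers the isomorphism types of the subtrees from the leaves upward, taking into account the one or two ordered vertices by which a subtree is attached. The numbers of the children of a node are recorded as colors on its vertices and ordered edges. Comparing two nodes is then an isomorphism test for two colored components, which is immediate for bonds and cycles.

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
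By Lemma~\ref{lem:3connected}, we may assume that the inputs $G,G'$ are colored $3$-connected graphs without a $K_{3,t}$ minor. Fix a triple $\tau_0$ in $G$. For each of the at most $n^3$ triples $\tau_0'$ in $G'$, we test whether some isomorphism maps $\tau_0$ to $\tau_0'$.

Ignoring the colors, compute the decompositions of $(G,\tau_0)$ and $(G',\tau_0')$ from Theorem~\ref{thm:decomposition}. Recall that their non-root nodes are indexed by connected sets $C$. We compute $\Iso(C,C')$, with respect to the colored graphs, for all pairs of such sets from either decomposition. We do so in order of increasing size. If $|C|\neq|C'|$, the result is empty.

Let $|C|=|C'|$, and let $J$ and $J'$ be the colored graphs induced on $N[C]$ and $N[C']$. Let $(X,\gamma)$ and $(X',\gamma')$ be the colored bags of the two nodes. The components of $J-X$ and $J'-X'$ are the children of the two nodes, so all pairs of them have already been treated. Hence we can compute the set $\Phi$ from Lemma~\ref{lem:glue}.

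By the invariance in Lemma~\ref{lem:bag}, every isomorphism from $J$ to $J'$ that maps $N(C)$ onto $N(C')$ also maps $X$ onto $X'$ and carries $\gamma$ to $\gamma'$. Conversely, every element of $\Phi$ maps $N(C)$ onto $N(C')$, because the colorings record the terminals. So $\Iso(C,C')$ is the restriction of $\Phi$ to $N(C)$.

Finally, we apply Lemma~\ref{lem:glue} to $G$ and $G'$ with their colored root bags. The result is non-empty if and only if an isomorphism maps $\tau_0$ to $\tau_0'$. Altogether, Lemma~\ref{lem:glue} is used $n^{O(1)}$ times, and the remaining work takes polynomial time.
\end{proof}

Graphs of Euler genus at most $g$ have no $K_{3,2g+3}$ minor, so we obtain the bound announced in the introduction.

\begin{corollary}\label{cor:genus}
Isomorphism of $n$-vertex graphs of Euler genus at most $g$ can be decided in time $2^{O((\log(g+2))^c)}\cdot n^{O(1)}$.
\end{corollary}

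\begin{remark}
The algorithm needs neither an embedding nor the value of $t$ or $g$. The excluded minor is used only for the existence of the classes $M_\tau$, the absence of full bulks, and the bound on the similarity classes in Lemma~\ref{lem:glue}. Each of these properties can be checked in polynomial time before it is used. So we can try $t=3,4,\dots$ until all checks succeed. This happens at the latest when neither input has a $K_{3,t}$ minor.
\end{remark}

\section{Conclusion}

We have shown that $1$-WL with three individualized vertices, combined with minimum cuts, decomposes $3$-connected graphs without a $K_{3,t}$ minor into parts with color classes of size $t^{O(1)}$. As a result, isomorphism of graphs of Euler genus $g$ reduces in polynomial time to the problem in Theorem~\ref{thm:babai} on $g^{O(1)}$ points. Any future improvement for that problem carries over to the dependence on $g$. Table~\ref{tab:bounds} compares the running times.

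\begin{table}[htbp]
\caption{Isomorphism tests for $n$-vertex graphs of Euler genus $g\ge2$.}
\label{tab:bounds}
\begin{center}
\begin{tabular}{|l|l|}
\hline
source & running time\\
\hline
Filotti and Mayer \cite{FilottiM80}, Miller \cite{Miller80} & $n^{O(g)}$\\
Kawarabayashi \cite{Kawarabayashi15} & $f(g)\cdot n$, with $f$ not explicit\\
Neuen \cite{Neuen22} & $n^{(\log g)^{O(1)}}$\\
Neuen \cite{Neuen24} & $2^{O(g^4\log g)}\cdot n^{O(1)}$\\
Corollary~\ref{cor:genus} & $2^{(\log g)^{O(1)}}\cdot n^{O(1)}$\\
\hline
\end{tabular}
\end{center}
\end{table}

We have not tried to optimize the exponents in Theorem~\ref{thm:decomposition} or the degree of the polynomial in $n$. It would be interesting to know whether the same dependence on $g$ is possible with a running time that is nearly linear in $n$.

Our method does not reach all excluded minors. Lemma~\ref{lem:lobes} relies on the fact that two overlapping connected sets with at most two neighbors each have a union with at most two neighbors, and this fails for three or more neighbors. In particular, we obtain no new bound for graphs of treewidth $k$, and the gap between the bounds on their WL dimension in \cite{KieferN22} is not closed here. A natural next question is whether graphs without a $K_h$ minor have invariant decompositions whose adhesion and color classes are bounded by a polynomial in $h$, after a constant number of vertices per bag have been fixed.

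\begin{thebibliography}{99}

\bibitem{Babai79}
L.~Babai. Monte-Carlo algorithms in graph isomorphism testing. Technical Report 79-10, Universit\'e de Montr\'eal, 1979.

\bibitem{Babai16}
L.~Babai. Graph isomorphism in quasipolynomial time. In \emph{Proc.\ STOC}, 2016. Full version arXiv:1512.03547.

\bibitem{CaiFI92}
J.-Y. Cai, M.~F\"urer, and N.~Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica}, 12(4), 1992.

\bibitem{FilottiM80}
I.~S. Filotti and J.~N. Mayer. A polynomial-time algorithm for determining the isomorphism of graphs of fixed genus. In \emph{Proc.\ STOC}, 1980.

\bibitem{FurstHL80}
M.~Furst, J.~Hopcroft, and E.~Luks. Polynomial-time algorithms for permutation groups. In \emph{Proc.\ FOCS}, 1980.

\bibitem{GarciaMRV26}
A.~Garc\'ia, P.~Montealegre, M.~R\'ios-Wilson, and J.~Valenzuela. The Weisfeiler--Leman dimension of planar graphs is two. arXiv:2612.02788, 2026.

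\bibitem{Grohe17}
M.~Grohe. \emph{Descriptive Complexity, Canonisation, and Definable Graph Structure Theory}. Cambridge University Press, 2017.

\bibitem{GroheK19}
M.~Grohe and S.~Kiefer. A linear upper bound on the Weisfeiler-Leman dimension of graphs of bounded genus. In \emph{Proc.\ ICALP}, 2019.

\bibitem{GroheNSW20}
M.~Grohe, D.~Neuen, P.~Schweitzer, and D.~Wiebking. An improved isomorphism test for bounded-tree-width graphs. \emph{ACM Trans.\ Algorithms}, 16(3), 2020.

\bibitem{GroheNW23}
M.~Grohe, D.~Neuen, and D.~Wiebking. Isomorphism testing for graphs excluding small minors. \emph{SIAM J.\ Comput.}, 52(1), 2023.

\bibitem{HelfgottBD17}
H.~A. Helfgott, J.~Bajpai, and D.~Dona. Graph isomorphisms in quasi-polynomial time. arXiv:1710.04574, 2017.

\bibitem{HopcroftT72}
J.~E. Hopcroft and R.~E. Tarjan. Isomorphism of planar graphs. In \emph{Complexity of Computer Computations}. Plenum Press, 1972.

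\bibitem{HopcroftT73}
J.~E. Hopcroft and R.~E. Tarjan. Dividing a graph into triconnected components. \emph{SIAM J.\ Comput.}, 2(3), 1973.

\bibitem{Kawarabayashi15}
K.~Kawarabayashi. Graph isomorphism for bounded genus graphs in linear time. arXiv:1511.02460, 2015.

\bibitem{KieferN22}
S.~Kiefer and D.~Neuen. The power of the Weisfeiler-Leman algorithm to decompose graphs. \emph{SIAM J.\ Discrete Math.}, 36(1), 2022.

\bibitem{KieferPS19}
S.~Kiefer, I.~Ponomarenko, and P.~Schweitzer. The Weisfeiler-Leman dimension of planar graphs is at most 3. \emph{J.\ ACM}, 66(6), 2019.

\bibitem{LokshtanovPPS17}
D.~Lokshtanov, Ma.~Pilipczuk, Mi.~Pilipczuk, and S.~Saurabh. Fixed-parameter tractable canonization and isomorphism test for graphs of bounded treewidth. \emph{SIAM J.\ Comput.}, 46(1), 2017.

\bibitem{LokshtanovPPS22}
D.~Lokshtanov, Ma.~Pilipczuk, Mi.~Pilipczuk, and S.~Saurabh. Fixed-parameter tractability of graph isomorphism in graphs with an excluded minor. In \emph{Proc.\ STOC}, 2022.

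\bibitem{Miller80}
G.~L. Miller. Isomorphism testing for graphs of bounded genus. In \emph{Proc.\ STOC}, 1980.

\bibitem{Neuen22}
D.~Neuen. Hypergraph isomorphism for groups with restricted composition factors. \emph{ACM Trans.\ Algorithms}, 18(3), 2022.

\bibitem{Neuen24}
D.~Neuen. Isomorphism testing parameterized by genus and beyond. \emph{SIAM J.\ Discrete Math.}, 38(1), 2024.

\bibitem{Seress03}
\'A.~Seress. \emph{Permutation Group Algorithms}. Cambridge University Press, 2003.

\bibitem{Tinhofer86}
G.~Tinhofer. Graph isomorphism and theorems of Birkhoff type. \emph{Computing}, 36, 1986.

\bibitem{WeisfeilerL68}
B.~Weisfeiler and A.~Leman. The reduction of a graph to canonical form and the algebra which appears therein. \emph{Nauchno-Technicheskaya Informatsia, Ser.~2}, 9, 1968.

\bibitem{Wiebking20}
D.~Wiebking. Graph isomorphism in quasipolynomial time parameterized by treewidth. In \emph{Proc.\ ICALP}, 2020.

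\end{thebibliography}

\end{document}
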